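\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}

\title{Measurable colorings and independent sets\\ in graphs generated by functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A graph generated by $n$ functions joins every point to its $n$ images. Such a graph can always be colored with $2n+1$ colors, but the usual proof relies on compactness, and a vertex may have uncountably many neighbors. Kechris, Solecki and Todorcevic asked how much of this bound survives when the functions are Borel and the coloring has to be definable.

We study this question with respect to an arbitrary Borel probability measure, and obtain two results. First, there is always a measurable coloring with $2n+1$ colors, which is best possible. Second, we determine how much is gained by excluding triangles. For finite graphs, and for graphs of bounded degree, the gain in the measure of the largest independent set is a logarithmic factor. We show that in general it is only doubly logarithmic: every triangle-free graph generated by $n$ Borel functions has a Borel independent set of measure $(1/2-o(1))\log\log n/n$, and some have none of measure more than $(1+o(1))\log\log n/n$. If all forward orbits are trees, the optimal constant is $1$.
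\end{abstract}

\section{Introduction}

Let $f_1,\dots,f_n$ be functions from a set $X$ to itself. The \emph{graph generated} by these functions has vertex set $X$, and two distinct points are adjacent if one is the image of the other under some $f_i$. Every finite subgraph has a vertex of degree at most $2n$. By greedy coloring and compactness, the chromatic number is therefore at most $2n+1$. The translations by $1,\dots,n$ on $\mathbb Z_{2n+1}$ generate a complete graph, so this cannot be improved.

The situation is much less clear if $X$ is a standard Borel space, the functions are Borel, and we ask for a definable coloring. Kechris, Solecki and Todorcevic~\cite{KST} showed that already one function can force the Borel chromatic number to be infinite. They asked whether it is at most $2n+1$ whenever it is finite. Palamourdas~\cite{Pal} proved a bound that is quadratic in $n$, and the bound $2n+1$ holds for commuting functions~\cite{MP}. Measurable colorings behave better, as Miller~\cite{Miller} showed that for one function three colors always suffice. Together these results give a quadratic bound on the measurable chromatic number, which is the best general bound known to us. We refer to~\cite{KM} for a survey of the problem and its measurable variants.

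A second classical theme is that graphs without triangles have independent sets that are larger by a logarithmic factor~\cite{AKS,Shearer}. This is known to persist in two directions. Bernshteyn~\cite{Ber} proved that triangle-free Borel graphs of maximum degree $\Delta$ have measurable chromatic number $O(\Delta/\log\Delta)$. Martinsson~\cite{Mar}, settling a conjecture of Harris~\cite{Harris}, proved that finite triangle-free $d$-degenerate graphs have fractional chromatic number $O(d/\log d)$. In particular, if a finite triangle-free graph is generated by $n$ functions, then for every probability measure on its vertices there is an independent set of measure $\Omega(\log n/n)$. It is natural to expect a common generalization for graphs generated by $n$ Borel functions.

In this paper we treat both questions. For colorings we show that measurability costs nothing. For triangle-free graphs we show that the expected generalization is false, and we find the correct order of magnitude.

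\subsection{Setting and results}

Throughout, $X$ is a standard Borel space, $G$ is the graph generated by Borel functions $f_1,\dots,f_n\colon X\to X$, and $\mu$ is a Borel probability measure on $X$. We do not assume that $\mu$ is invariant or quasi-invariant, or that the functions are countable-to-one. We write $\chi_\mu(G)$ for the least number of colors in a $\mu$-measurable proper coloring of $G$, and $\alpha_\mu(G)$ for the supremum of $\mu(I)$ over all Borel independent sets $I$. Logarithms are natural.

Our first result settles the measurable version of the question of Kechris, Solecki and Todorcevic.

\begin{theorem}\label{thm:color}
For every graph $G$ generated by $n$ Borel functions and every $\mu$ we have $\chi_\mu(G)\le 2n+1$.
\end{theorem}

The coloring that we construct is Borel outside a null set. We make no claim about colorings that are Borel everywhere.

It follows that the smallest possible value of $\alpha_\mu(G)$ is exactly $1/(2n+1)$. Our second result concerns the same quantity for triangle-free graphs. The \emph{forward orbit} of a point consists of the point and its images under all compositions of the $f_i$. We call $G$ \emph{forward acyclic} if no forward orbit induces a subgraph that contains a cycle. Every forest is forward acyclic. Every forward acyclic graph is triangle-free, because a triangle lies in the forward orbit of one of its vertices.

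\begin{theorem}\label{thm:indep}
For every $\varepsilon>0$ the following holds for all sufficiently large $n$.
\begin{enumerate}[(i)]
\item If $G$ is triangle-free, then $\alpha_\mu(G)\ge (1/2-\varepsilon)\log\log n/n$ for every $\mu$.
\item If $G$ is forward acyclic, then $\alpha_\mu(G)\ge (1-\varepsilon)\log\log n/n$ for every $\mu$.
\item There are a forward acyclic graph $G$ generated by $n$ Borel functions and a measure $\mu$ such that $\alpha_\mu(G)\le (1+\varepsilon)\log\log n/n$.
\end{enumerate}
\end{theorem}

Thus excluding triangles always helps, but by a factor that is exponentially smaller than in the finite case. For forward acyclic graphs the answer is asymptotically exact. For general triangle-free graphs our bounds differ by a factor of two, and we do not know which of them is closer to the truth. We also note that excluding triangles cannot improve Theorem~\ref{thm:color} by more than a factor of two, since the graph in (iii) has $\chi_\mu(G)\ge n+1$ (Remark~\ref{rem:chi}).

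\subsection{Outline}

The common difficulty in both theorems is that a point can inspect its $n$ images, but it cannot take account of all its preimages. Section~\ref{sec:prelim} fixes notation that reflects this asymmetry.

In Section~\ref{sec:color} we prove Theorem~\ref{thm:color} by a recoloring process. An uncolored point takes a color that none of its images has, and the preimages that now conflict with it lose their colors. This makes progress with respect to a suitable auxiliary measure. The measure plays the role of the Perron eigenvector in the work of Knox and \v{S}\'amal~\cite{KS} on majority colorings of finite digraphs. Convergence follows from the Borel--Cantelli lemma, as in the recoloring argument of Conley and Tamuz~\cite{CT}.

In Section~\ref{sec:indep} we prove Theorem~\ref{thm:indep}. For the lower bounds we use a capped version of the random selection process of Martinsson~\cite{Mar}. That process needs an ordering in which all arcs point backwards, which is not available here. We therefore run it twice, in opposite directions. Two opposite passes have been used for other coloring problems, see for example~\cite{Pal,KOSZW}. What is new is that the two passes can be analyzed jointly, and that they lose exactly one logarithm. For the upper bound we expose a random point one generation at a time. We show that the conditional probability of lying in a large independent set could never rise substantially above $1/\log n$.

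\section{Preliminaries and Definitions}\label{sec:prelim}

We identify $X$ with a Borel subset of $\{0,1\}^{\mathbb N}$, and write $x|k$ for the string of the first $k$ digits of $x$.

We orient every edge of $G$ from a point to its image. If each endpoint is an image of the other, we orient the edge towards the lexicographically larger one. In this way every edge receives exactly one direction. The out-neighbors of $x$ are called its \emph{parents}, and they form a set
\[
P(x)\subseteq\{f_1(x),\dots,f_n(x)\}\setminus\{x\}.
\]
A statement about the parents of $x$ quantifies over finitely many Borel functions of $x$. For this reason the sets constructed below from such statements are Borel.

We start with a well-known fact from~\cite{KST}, and include its short proof.

\begin{lemma}\label{lem:layers}
There is a partition of $X$ into countably many Borel independent sets $X_1,X_2,\dots$.
\end{lemma}
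\begin{proof}
Let $k(x)$ be the least $k\ge1$ such that $x|k\ne y|k$ for all $y\in P(x)$, and label $x$ with the finite string $x|k(x)$. If a parent $y$ of $x$ had the same label, then $y|k(x)=x|k(x)$, which is impossible. So the points with a given label form a Borel independent set.
\end{proof}

We will also need the following standard bound on lower tails.

\begin{lemma}[Chernoff]\label{lem:chernoff}
Let $Y$ be a sum of independent random variables with values in $[0,b]$. Then for every $0\le\eta\le1$,
\[
\Pr[Y\le(1-\eta)\EE Y]\le \exp\bigl(-\eta^2\,\EE Y/(2b)\bigr).
\]
\end{lemma}

\section{Measurable Colorings}\label{sec:color}

With $2n+1$ colors, a point always has $n+1$ colors that its parents do not use. If it takes one of them at random, then each of its preimages is in conflict with probability at most $1/(n+1)$. So we expect to make progress as long as the preimages of a set weigh less than $n+1$ times the set itself. This need not be true for $\mu$, and our first step is to replace $\mu$ by a measure for which it is.

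\subsection{The auxiliary measure}

Let $\lambda=n+1/2$.

\begin{lemma}\label{lem:nu}
There is a finite Borel measure $\nu\ge\mu$ such that every Borel set $A$ satisfies
\begin{equation}\label{eq:nu}
\sum_{i=1}^n\nu(f_i^{-1}(A))\le\lambda\,\nu(A).
\end{equation}
\end{lemma}
\begin{proof}
For a finite Borel measure $\rho$ define $(Q\rho)(A)=\sum_i\rho(f_i^{-1}(A))$, and let $\nu=\sum_{j\ge0}\lambda^{-j}Q^j\mu$. The total mass of $Q^j\mu$ is $n^j$, so $\nu$ is finite. Moreover, $\nu\ge\mu$ and $Q\nu=\lambda(\nu-\mu)\le\lambda\nu$.
\end{proof}

\subsection{One recoloring step}

A \emph{partial coloring} is a Borel map $c\colon X\to\{0,1,\dots,2n+1\}$ such that no two adjacent points have the same nonzero value. We write $U(c)=c^{-1}(0)$ for the set of uncolored points.

\begin{lemma}\label{lem:step}
Let $c$ be a partial coloring and let $J\subseteq U(c)$ be a Borel independent set. Then there are a Borel set $K\subseteq X\setminus U(c)$ with
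\[
\nu(K)\le\Bigl(1-\frac1{2n+2}\Bigr)\nu(J)
\]
and a partial coloring $c'$ that agrees with $c$ outside $J\cup K$ and satisfies $U(c')=(U(c)\setminus J)\cup K$.
\end{lemma}
\begin{proof}
For $x\in J$ let $\ell_1(x)<\dots<\ell_{n+1}(x)$ be the $n+1$ smallest nonzero colors that do not occur on $P(x)$. For $1\le a\le n+1$ let
\[
K_a=\{y\in X : c(y)=\ell_a(x)\text{ for some }x\in P(y)\cap J\}.
\]
For given $y$ and $x$ there is at most one $a$ with $c(y)=\ell_a(x)$. Hence $y$ lies in at most $|P(y)\cap J|\le\sum_i\one[f_i(y)\in J]$ of the sets $K_a$. Integrating and using~\eqref{eq:nu}, we get $\sum_a\nu(K_a)\le\lambda\nu(J)$. Choose $a$ with $\nu(K_a)\le\lambda\nu(J)/(n+1)$, and put $K=K_a$. Define $c'=\ell_a$ on $J$, $c'=0$ on $K$, and $c'=c$ elsewhere.

It remains to check that $c'$ is a partial coloring. A new conflict would involve a point $x\in J$ and, as $J$ is independent, a neighbor $y\notin J$ with $c'(y)=c(y)=\ell_a(x)$. If $y$ is a parent of $x$, this contradicts the definition of $\ell_a(x)$. If $x$ is a parent of $y$, then $y\in K$, and so $c'(y)=0$.
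\end{proof}

\subsection{Convergence -- proof of Theorem~\ref{thm:color}}

\begin{proof}[Proof of Theorem~\ref{thm:color}]
Start with $c_0\equiv0$. Given $c_t$, choose a Borel independent set $J_t\subseteq U(c_t)$ whose $\nu$-measure is at least half the supremum over all such sets. Let $K_t$ and $c_{t+1}$ be given by Lemma~\ref{lem:step}. Then
\[
\nu(U(c_{t+1}))\le\nu(U(c_t))-\frac{\nu(J_t)}{2n+2},
\]
and consequently
\begin{equation}\label{eq:summable}
\sum_{t\ge0}\nu(J_t\cup K_t)\le2\sum_{t\ge0}\nu(J_t)\le(4n+4)\,\nu(X)<\infty.
\end{equation}
By the Borel--Cantelli lemma, the sequence $c_t(x)$ is eventually constant for $\nu$-almost every $x$. Denote its limit by $c(x)$.

We claim that $c(x)\ne0$ almost everywhere. Otherwise there is an $s$ such that $\bigcap_{t\ge s}U(c_t)$ has positive measure. By Lemma~\ref{lem:layers} this set contains a Borel independent set $J$ with $\nu(J)>0$. But then $\nu(J_t)\ge\nu(J)/2$ for all $t\ge s$, contradicting~\eqref{eq:summable}.

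Thus $c$ is a Borel proper coloring of a $\nu$-conull Borel set. Let $X'$ be the set of points whose entire forward orbit lies in this set. By~\eqref{eq:nu}, preimages of null sets are null, so $X'$ is a conull Borel set. Moreover, no point of $X'$ has a parent in $Z=X\setminus X'$.

Finally, we extend the restriction of $c$ to $X'$ over $Z$. For $z\in Z$ let $d(z)=|P(z)\cap Z|$. The only neighbors of $z$ in $X'$ are parents, so at least
\[
2n+1-(n-d(z))\ge2d(z)+1
\]
colors are available at $z$. A finite nonempty set $F\subseteq Z$ spans at most $\sum_{z\in F}d(z)$ edges, and hence contains a point $z$ with at most $2d(z)$ neighbors in $F$. By induction, every finite subset of $Z$ can be properly colored with available colors, and by compactness so can $Z$. Since $\mu(Z)\le\nu(Z)=0$, the resulting coloring of $X$ is $\mu$-measurable.
\end{proof}

\section{Independent Sets in Triangle-Free Graphs}\label{sec:indep}

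In this section we write $L=\log\log n$, and all asymptotic notation refers to $n\to\infty$.

We first explain where the double logarithm comes from. Suppose that we visit the sets of Lemma~\ref{lem:layers} one after the other. In one pass, a vertex can only react to the parents that are visited before it. Martinsson's process shows that we can select a fraction of about $\log n/n$ of the vertices, so that no selected vertex has a selected parent of this kind. A typical selected vertex still has up to about $\log n$ selected parents that were visited later. We deal with these in a second pass in the opposite direction. It keeps a fraction of about $\log\log n/\log n$ of the vertices selected in the first.

\subsection{A single sweep}

Let $D$ be a finite triangle-free oriented graph in which every vertex $v$ has a set $P(v)$ of at most $n$ parents. We assume that the vertices are partitioned into independent sets, called \emph{layers}, numbered $1,\dots,T$. We call $D$ forward acyclic if, for every $v$, the set $R(v)$ of vertices reachable from $v$ (including $v$) induces a subgraph with no undirected cycle. In that case the sets $R(p)$, $p\in P(v)$, are pairwise disjoint and do not contain $v$.

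A \emph{sweep} is specified by a direction (increasing or decreasing), a set $A$ of vertices, and numbers $0<w<\delta<1$. It visits the layers in the given direction. Let $P^-(v)$ be the set of parents of $v$ that are visited before $v$. Every vertex $v$ has an independent clock $\xi_v$, which is exponentially distributed with mean one. When $v$ is visited, we define its \emph{weight} and its \emph{rate} by
\[
W(v)=w\,\one[v\in A]\prod_{p\in P^-(v)}M(p)
\qquad\text{and}\qquad
V(v)=W(v)\,\one[W(v)\le\delta].
\]
The vertex is \emph{selected} if $\xi_v<V(v)$, and we put
\[
M(v)=\one[v\text{ is not selected}]\;e^{V(v)}.
\]
Let $S$ be the set of selected vertices. Whatever the values of the clocks are, we have $S\subseteq A$ and
\begin{equation}\label{eq:valid}
v\in S\quad\Longrightarrow\quad P^-(v)\cap S=\emptyset.
\end{equation}
We also write
\[
Y(v)=\sum_{p\in P^-(v)}V(p)\qquad\text{and}\qquad y=\log(\delta/w).
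\]
The weight $W(v)$ is either $0$ or $we^{Y(v)}$, so that $V(v)=W(v)\one[Y(v)\le y]$.

For the analysis we expose the clocks one at a time, in an order that is consistent with the sweep. Call a bounded nonnegative random variable a \emph{fair factor at $v$} if it is determined once $\xi_v$ is exposed, and has conditional mean one given the clocks exposed before $\xi_v$. Since $V(v)$ is determined by those clocks, $M(v)$ is a fair factor at $v$. By successive conditioning,
\begin{equation}\label{eq:fair}
\text{a product of fair factors at distinct vertices has mean one.}
\end{equation}

\begin{lemma}\label{lem:sweep}
Let $v\in A$ and $m=|P^-(v)\cap A|$. Then $\EE V(v)\le w$, and the following holds.
\begin{enumerate}[(i)]
\item $(1-\delta)\,w\,(1-wm/y)\le\Pr[v\in S]\le w$.
\item If $p\in P(v)\setminus P^-(v)$, then $\Pr[v\in S\text{ and }p\in S]\le w^2$.
\item If $D$ is forward acyclic, then $\Pr[v\in S]\ge(1-\delta)\,w\Pr[Y(v)\le y]$.
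\end{enumerate}
\end{lemma}
\begin{proof}
By~\eqref{eq:fair} we have $\EE V(v)\le\EE W(v)=w$. Since $\Pr[v\in S]=\EE[1-e^{-V(v)}]$ and $0\le V(v)\le\delta$, we also have
\begin{equation}\label{eq:rate}
(1-\delta)\,\EE V(v)\le\Pr[v\in S]\le\EE V(v).
\end{equation}
This gives the upper bound in (i).

Now let $p$ be any parent of $v$. As $D$ is triangle-free, the sets $P^-(v)$ and $P^-(p)$ are disjoint. Therefore~\eqref{eq:fair} yields
\[
\EE[W(v)V(p)]\le\EE[W(v)W(p)]=w^2\,\one[p\in A].
\]
Using $\one[Y(v)\le y]\ge1-Y(v)/y$, we obtain
\[
\EE V(v)\ge\EE W(v)-\frac1y\sum_{p\in P^-(v)}\EE[W(v)V(p)]\ge w-\frac{w^2m}{y}.
\]
Together with~\eqref{eq:rate}, this proves (i).

For (ii), define $N=\one[v\in S]/(1-e^{-V(v)})$ if $V(v)>0$, and $N=1$ otherwise. A positive rate is at least $w$, so $N$ is bounded, and it is a fair factor at $v$. From $1-e^{-V(v)}\le W(v)$ we get $\one[v\in S]\le W(v)N$. The vertex $p$ is visited after $v$, and given all earlier clocks it is selected with probability at most $W(p)$. Hence
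\[
\Pr[v\in S\text{ and }p\in S]\le\EE[W(v)\,N\,W(p)].
\]
The sets $P^-(v)$, $\{v\}$ and $P^-(p)$ are pairwise disjoint, because $D$ has no triangles and every edge has only one direction. By~\eqref{eq:fair}, the right-hand side is at most $w^2$.

For (iii), note that $V(p)$ depends only on the clocks in $R(p)\setminus\{p\}$. If $D$ is forward acyclic, then the clocks of the vertices in $P^-(v)$ are therefore independent of the rates of all these vertices. Given the rates, the factors $M(p)$, $p\in P^-(v)$, are independent and have mean one. It follows that $\EE V(v)=w\Pr[Y(v)\le y]$, and we conclude with~\eqref{eq:rate}.
\end{proof}

\subsection{Two opposite sweeps}

Fix a constant $0<\gamma\le1$, and set
\[
\delta=\frac1L,\qquad w_1=\frac{\log n}{nL},\qquad w_2=\frac{\gamma L^2}{\log n}.
\]
For large $n$ we have $w_1,w_2<\delta<1$. The numbers $y_j=\log(\delta/w_j)$ satisfy
\begin{equation}\label{eq:param}
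y_1=(1-o(1))\log n,\qquad y_2=(1-o(1))L,\qquad\text{and moreover}\qquad w_1w_2=\gamma L/n.
\end{equation}

We choose a direction by a fair coin. The first sweep runs in this direction, with $w=w_1$ and with $A$ the set of all vertices. Let $C$ be the set that it selects. The second sweep runs in the opposite direction, with fresh clocks, $w=w_2$ and $A=C$. Let $I\subseteq C$ be the set that it selects. Every parent of a vertex is visited before that vertex in one of the two sweeps. By~\eqref{eq:valid}, the set $I$ is therefore independent, for all values of the clocks.

\begin{lemma}\label{lem:two}
Let $0<\varepsilon<1/2$ and let $n$ be sufficiently large in terms of $\varepsilon$. Then every vertex $v$ of $D$ satisfies the following.
\begin{enumerate}[(i)]
\item If $\gamma=1$, then $\Pr[v\in I]\ge(1/2-\varepsilon)L/n$.
\item If $\gamma=1-\varepsilon/2$ and $D$ is forward acyclic, then $\Pr[v\in I]\ge(1-\varepsilon)L/n$.
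\end{enumerate}
\end{lemma}
\begin{proof}
Fix the direction for the moment. Let $P^+$ be the set of parents of $v$ that the first sweep visits after $v$. These are exactly the parents that the second sweep visits before $v$. Since $w_1n/y_1=o(1)$, Lemma~\ref{lem:sweep}~(i) gives
\begin{equation}\label{eq:first}
\Pr[v\in C]=(1-o(1))\,w_1.
\end{equation}
Here and below the error terms are uniform in $D$ and $v$.

We first show (i). Condition on the first sweep and apply Lemma~\ref{lem:sweep}~(i) to the second. This gives
\[
\Pr[v\in I\mid C]\ge(1-\delta)\,w_2\,\one[v\in C]\Bigl(1-\frac{w_2\,|P^+\cap C|}{y_2}\Bigr).
\]
By Lemma~\ref{lem:sweep}~(ii), applied to the first sweep, we have $\EE\bigl[\one[v\in C]\,|P^+\cap C|\bigr]\le w_1^2|P^+|$. Taking expectations and using~\eqref{eq:param} and~\eqref{eq:first}, we find
\[
\Pr[v\in I]\ge(1-\delta)\,w_1w_2\Bigl(1-o(1)-\frac{w_1w_2|P^+|}{y_2}\Bigr)
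=\frac Ln\Bigl(1-\frac{|P^+|}{n}-o(1)\Bigr).
\]
Every parent of $v$ belongs to $P^+$ for exactly one of the two directions. So the average of $|P^+|$ is at most $n/2$, and (i) follows.

For (ii), let $V_2(p)$ denote the rate of $p$ in the second sweep, and let $Y_2=\sum_{p\in P^+}V_2(p)$. Applying Lemma~\ref{lem:sweep}~(iii) conditionally on the first sweep, and then taking expectations, we get
\[
\Pr[v\in I]\ge(1-\delta)\,w_2\Pr[v\in C\text{ and }Y_2\le y_2].
\]
The variable $V_2(p)$ depends only on the clocks, of both sweeps, in $R(p)$. The event $v\in C$ depends only on the clocks at $v$ and in the sets $R(p)$ with $p\in P(v)\setminus P^+$. All these sets are disjoint. Hence the event $v\in C$ and the variables $V_2(p)$, $p\in P^+$, are mutually independent.

Each $V_2(p)$ lies in $[0,\delta]$ and has mean at most $w_2\Pr[p\in C]\le w_1w_2$. Thus $\EE Y_2\le\gamma L$ and $\operatorname{Var}Y_2\le\delta\gamma L\le1$. As $y_2-\gamma L\to\infty$, Chebyshev's inequality gives $\Pr[Y_2\le y_2]=1-o(1)$. By~\eqref{eq:first} we conclude that $\Pr[v\in I]\ge(1-o(1))\gamma L/n$, which proves (ii).
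\end{proof}

\subsection{Borel sets -- proof of Theorem~\ref{thm:indep} (i) and (ii)}

We cannot assign independent clocks to all points of $X$ in a Borel way. However, the fate of a point depends on only finitely many clocks, and so it suffices to attach clocks to long initial strings.

\begin{proof}[Proof of Theorem~\ref{thm:indep} (i) and (ii)]
We may assume that $\varepsilon<1/2$. Choose $\gamma$ as in the relevant part of Lemma~\ref{lem:two}, and let $\beta$ be the lower bound given there. Let $\eta>0$. With the sets of Lemma~\ref{lem:layers}, choose $T$ so that $X^*=X_1\cup\dots\cup X_T$ has measure more than $1-\eta$. We work in the oriented graph induced by $X^*$, with layers $X_1,\dots,X_T$. As there are finitely many layers and each point has finitely many parents, the two sweeps are well defined for any assignment of clocks, and they produce an independent set $I$.

For $x\in X^*$ let $B(x)$ be the finite set of points that can be reached from $x$ along at most $2T$ arcs inside $X^*$. In each sweep, information travels only along paths that are monotone in the layers, and these have fewer than $T$ arcs. So $x\in I$ holds if and only if it holds when the two sweeps are run on the finite graph induced by $B(x)$. This graph is triangle-free, and it is forward acyclic if $G$ is.

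Call $x\in X^*$ \emph{$k$-good} if the strings $z|k$, $z\in B(x)$, are distinct. The sets of $k$-good points are Borel and increase to $X^*$. Fix $k$ such that the $k$-good points have measure at least $1-\eta$. Now draw two independent exponential clocks for each of the $2^k$ strings of length $k$, and let every point $z$ use the clocks of $z|k$, one in each sweep. Then the relation $x\in I$ is Borel jointly in $x$, the direction and these finitely many clocks. If $x$ is $k$-good, the clocks on $B(x)$ are independent, and so $\Pr[x\in I]\ge\beta$ by Lemma~\ref{lem:two}.

By Fubini's theorem, $\EE\mu(I)\ge(1-\eta)\beta$. Hence some outcome gives a Borel independent set of at least this measure. Since $\eta$ was arbitrary, $\alpha_\mu(G)\ge\beta$.
\end{proof}

\subsection{The upper bound -- proof of Theorem~\ref{thm:indep} (iii)}

Let $\mathcal W$ be the set of finite words over $\{1,\dots,n\}$, including the empty word. Let $X$ be the set of injective maps $x\colon\mathcal W\to[0,1]$, and let $\mu$ be the product of Lebesgue measures, which gives $X$ full measure. Define
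\[
f_i(x)(u)=x(iu)\qquad\text{for }u\in\mathcal W.
\]
In other words, a point is a labeled $n$-ary tree, and its images are the subtrees below the root. As all labels are distinct, every forward orbit induces an $n$-ary tree, so the generated graph $G$ is forward acyclic. If $x$ has law $\mu$, then $f_1(x),\dots,f_n(x)$ are independent and each has law $\mu$.

The idea of the proof is as follows. If we are to become confident that $x$ lies in an independent set $I$, then we must first be confident that none of its images does. Suppose that each image has conditional probability at most $1/\log n$ of lying in $I$. Then the sum of these probabilities is so well concentrated that it is practically never much smaller than $n\mu(I)$. This keeps the conditional probability for $x$ below roughly $e^{-n\mu(I)}$. If that number is less than $1/\log n$, the argument repeats forever.

\begin{proof}[Proof of Theorem~\ref{thm:indep} (iii)]
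Suppose that $I$ is a Borel independent set whose measure $\alpha$ satisfies $n\alpha\ge(1+\varepsilon)L$. Let $\mathcal F_j$ be the $\sigma$-algebra generated by the labels $x(u)$ of the words of length less than $j$, and let $Z_j=\EE[\one_I\mid\mathcal F_j]$. In particular, $Z_0=\alpha$. Since $I$ is independent and $f_i(x)\neq x$, we have
\[
\one_I(x)\le\prod_{i=1}^n\bigl(1-\one_I(f_i(x))\bigr).
\]
Given $\mathcal F_{j+1}$, the points $f_i(x)$ are independent, and $f_i(x)$ lies in $I$ with probability $Z_j(f_i(x))$. Therefore, almost surely,
\begin{equation}\label{eq:recursion}
Z_{j+1}(x)\le\prod_{i=1}^n\bigl(1-Z_j(f_i(x))\bigr)\le\exp\Bigl(-\sum_{i=1}^nZ_j(f_i(x))\Bigr).
\end{equation}

Put $\theta=1/\log n=e^{-L}$. We show by induction that, if $n$ is large enough in terms of $\varepsilon$, then
\begin{equation}\label{eq:barrier}
\mu(Z_j>\theta)\le n^{-2}\qquad\text{for all }j\ge0.
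\end{equation}
Taking expectations in~\eqref{eq:recursion} for $j=0$ gives $\alpha\le e^{-n\alpha}\le\theta$, which settles the case $j=0$.

Assume that~\eqref{eq:barrier} holds for some $j$, and consider
\[
Y=\sum_{i=1}^n\min\{Z_j(f_i(x)),\theta\}.
\]
The summands are independent and lie in $[0,\theta]$. Since $\EE Z_j=\alpha$ and $Z_j\le1$, each of them has mean at least $\alpha-n^{-2}$. Thus $\EE Y\ge(1+\varepsilon/2)L$ for large $n$. By~\eqref{eq:recursion}, the event $Z_{j+1}>\theta$ implies $Y<L$. Applying Lemma~\ref{lem:chernoff} with $\eta=\varepsilon/(2+\varepsilon)$, we obtain
\[
\mu(Z_{j+1}>\theta)\le\Pr[Y\le(1-\eta)\EE Y]\le\exp\bigl(-\eta^2L\log n/2\bigr)\le n^{-2},
\]
provided that $L\ge4/\eta^2$. This completes the induction.

By the martingale convergence theorem, $Z_j\to\one_I$ almost surely. Hence~\eqref{eq:barrier} and Fatou's lemma give $\alpha\le n^{-2}$, contradicting $n\alpha\ge(1+\varepsilon)L$.
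\end{proof}

\begin{remark}\label{rem:chi}
The same graph has $\chi_\mu(G)\ge n+1$ for every $n$. Indeed, consider a measurable proper coloring with at most $n$ colors, and call a color \emph{essential} if its class has positive measure. The $n$ images of a random point are independent, so with positive probability they display all essential colors. The point itself then has a color that is not essential, and this has probability zero.
\end{remark}

\end{document}
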